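\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\intr}{\operatorname{int}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Crystallization of a hard polyhedron in the continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
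\maketitle

\begin{abstract}
We prove that identical hard particles moving in continuous space can crystallize.
For every $d\ge3$ we construct a connected polyhedron such that the gas of its non-overlapping translates in $\R^d$ has, at all large fugacities, a Gibbs measure whose translation symmetry group is exactly $\Z^d$.
All but a prescribed small fraction of the particles lie close to lattice sites.
The interaction is a pure hard core of finite range, and no restriction is placed on defects.
The proof uses a volume allocation to build a well-connected scaffold of particles, given which the positions of the remaining particles modulo $\Z^d$ form an exact ferromagnet of plane rotators.
\end{abstract}

\section{Introduction}

Recently, He~\cite{He} gave a criterion for high-fugacity crystallization of hard-core lattice particles in terms of volume allocations, continuing the work of Jauslin--Lebowitz~\cite{JL}, He--Jauslin~\cite{HJ} and Mazel--Stuhl--Suhov~\cite{MSS}.
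In these works the particles are confined to a lattice from the outset, so the symmetry to be broken is discrete.
As explained in~\cite{HJ}, the lattice stands in for a harder problem: to show that hard particles in $\R^d$ can break the \emph{continuous} translation symmetry and select a lattice by themselves.
In this paper we show that they can.
For every $d\ge3$ we construct a single polyhedron whose translates crystallize at all large fugacities (Theorem~\ref{thm:main}).

To our knowledge, the published literature contains no proof of positive-temperature translational order for a continuum particle system in Euclidean space with a translation-invariant pair interaction of finite range.
The closest precedent is due to Bowen--Lyons--Radin--Winkler~\cite{BLRW}, who proved a fluid/solid transition for a planar hard particle with interlocking teeth, without breaking translation invariance.
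The strategy of designing the shape to suit the proof comes from them.
The continuum transitions of Ruelle~\cite{Ruelle71} and Lebowitz--Mazel--Presutti~\cite{LMP}, and the recent ones in~\cite{DRC,OAI}, concern composition, density or singularities of the free energy.
Periodic states are known for the one-dimensional Coulomb gas~\cite{Kunz}, whose interaction has infinite range.
Long-range order is also known in crystal models with a built-in reference lattice~\cite{Gaal,HMR,GT}, and hard disks have a phase transition in the hyperbolic plane~\cite{BMP}.
In the Euclidean plane, by contrast, translation invariance cannot be broken for a broad class of hard-core interactions~\cite{Rich}.

A continuous symmetry cannot be broken by a Peierls argument alone, and hard particles in the continuum offer no evident reflection positivity or correlation inequality.
We therefore arrange for a ferromagnet to be contained in the model exactly.
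At high fugacity our particles assemble into molecules.
A few particles of each molecule form a frame, which confines another particle, the spin, to a cube whose side is one period.
The position of the spin modulo the period is then uniform on a torus, wherever the frame may be.
Further particles couple the spins of nearby molecules.
Given the frames, the spins form a rotator model on a random graph, and a global rotation of these rotators translates the density wave that they form.
Conditioning in order to expose a ferromagnet is a familiar device for continuum gases with internal spins~\cite{GG,GH}; here the spin is part of the position.

Three difficulties remain.
First, any particle may be missing, and a damaged frame could exert a field on its neighbors.
An inclusion--exclusion identity built into the shape makes this field vanish identically.
Second, the frames may have dislocations or cracks.
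We do not prove that the frames are ordered, only that their graph is well connected, and this follows from a volume allocation in the spirit of~\cite{He}.
Third, the rotator model must be shown to order on such a graph.
For this we use the unpredictable paths of Benjamini--Pemantle--Peres~\cite{BPP}.
They were applied to continuous spins in~\cite{AMMSS,GS}, and the XY model on percolation clusters was treated in~\cite{DG}.
Our weights are not of the XY form, so we combine these paths with a short moment argument for integer currents.
Section~\ref{sec:cryst} carries out these steps for a suitable exclusion set, and Section~\ref{sec:app} realizes that set by a polyhedron.

\begin{remark}
The polyhedron is non-convex and intricate, and the particles translate but do not rotate.
As in lattice gases of extended particles, the particle is much larger than the lattice spacing, so most lattice sites carry no particle center.
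We make no claim about hard spheres or other convex bodies.
\end{remark}

\section{Slotted exclusion sets and crystallization}\label{sec:cryst}

\subsection{The model}

Fix $d\ge3$.
We write $|x|$ for the supremum norm of a vector, $|S|$ for Lebesgue measure, $\#S$ for cardinality, and $\Lambda_r:=[-r,r]^d$.
A \textbf{polyhedron} is a finite union of full-dimensional convex polytopes whose interior is connected.
Two translates $x+T$ and $y+T$ of a polyhedron overlap precisely when $y-x$ lies in the \textbf{exclusion set} $K:=\intr T-\intr T$.

More generally, let $K=-K$ be a bounded measurable neighborhood of the origin.
A set $X\subset\R^d$ is an \textbf{admissible configuration} if $y-x\notin K$ for all distinct $x,y\in X$; its points are called particles.
Let $\lambda$ be the measure on finite sets given by $\sum_n\frac1{n!}\,dx_1\cdots dx_n$.
It satisfies
\begin{equation}\label{eq:split}
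\int\sum_{Y\subset X}\Phi(Y,X\setminus Y)\,\lambda(dX)=\iint\Phi(Y,Z)\,\lambda(dY)\,\lambda(dZ)\qquad(\Phi\ge0).
\end{equation}
A \textbf{Gibbs measure} at fugacity $z$ is a law on admissible configurations such that, given the particles outside any bounded region, the configuration $Y$ inside has law proportional to $z^{\#Y}\lambda(dY)$, restricted to admissible completions.
Changing $K$ by a null set does not change the Gibbs measures.

\subsection{The assumptions}\label{sec:assumptions}

Our exclusion set is a large cube from which finitely many tiny slots have been removed.
The construction and the proof use the parameters
\begin{equation}\label{eq:order}
\alpha\ \text{(small)},\quad \ell\ \text{(large)},\quad \tau\ \text{(small)},\quad L\ \text{(large)},\quad \delta\ \text{(small)},\quad z\ \text{(large)}.
\end{equation}
They are chosen in this order, each sufficiently small or large in terms of the preceding ones, and all statements below are understood in this sense.
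The period of the crystal will be $\tau$.
The number $\ell$ is an integer and $L$ is a multiple of $\ell^2$.
The letter $C$ denotes constants depending only on $d$.
Put
\[
R:=\ell+1,\qquad \cD:=\{e_j,\ \ell e_j\mid 1\le j\le d\}.
\]

\paragraph{Roles.}
Let $A=A_+\sqcup(-A_+)$ be a finite set of \textbf{roles}, where $-A_+$ is a formal copy of $A_+$.
The set $A_+$ consists of:
\begin{itemize}[nosep]
\item $2^{d-1}$ \textbf{frame} roles, one of which is the \textbf{anchor} $o$;
\item one \textbf{spin} role $\sigma$;
\item $4d^2$ \textbf{coupler} roles $c(v,i)$, with $v\in\pm\cD$ and $1\le i\le d$;
\item \textbf{follower} roles, enough to make up a fraction at least $1-\alpha$ of $A_+$.
\end{itemize}
The role $-a$ is of the same kind as $a$, but only $o$ is called the anchor.
Let $F\subset A$ be the set of all $2^d$ frame roles, and let $m:=\#A$.
It will be important that $m$ does not depend on $\ell$.
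We write $C_m$ for constants depending only on $d$ and $m$.

Fix $0<\eta\le1/100$ with $m-1\le(m-\frac12)(1-6\eta)^d$.
Choose offsets $p_a\in\mathbb Q^d$, with $p_{-a}=-p_a$, as follows.
Each orthant contains exactly one $p_f$ with $f\in F$, and the coordinates of these vectors have absolute values in $[3\eta/4,\eta]$.
All other offsets satisfy $|p_a|\le\eta/4$.
Finally, $\sum_{a\in A_+}q_ap_a\ne0$ for every integer vector $q$ with $0<\|q\|_1\le6$.
We take $1/\tau$ to be an integer with $p_a/\tau\in\Z^d$ for all $a$.

\paragraph{Slots.}
The set of \textbf{slots} is
\[
W:=\{n+p_b-p_a\mid n\in\Z^d,\ |n|\le R,\ a,b\in A\}\setminus\{0\}.
\]
Let $(\se_a)$ be the standard basis of $\Z^{A_+}$, and put $\se_{-a}:=-\se_a$.
A slot determines $n$ and its \textbf{label} $\se_b-\se_a$.
It therefore determines $(a,b)$ up to replacement by $(-b,-a)$, unless $a=b$.

To each slot we attach a set $U_w\subset\R^d$, with $U_{-w}=-U_w$, and we write $U(n,a,b):=U_{n+p_b-p_a}$.
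This will be the set of displacements, in units of $\tau$, that the slot permits.
Let $M:=20\cdot2^{\#F}+7$.
The \textbf{default} values are
\[
U(n,a,b)=\begin{cases}
\Lambda_1&\text{if $a\ne b$ are both in $F$ and $n=0$},\\
\Lambda_4&\text{if $a\ne b$ are both in $F$ and $n\ne0$},\\
\Lambda_M&\text{if exactly one of $a,b$ is in $F$},\\
\Lambda_{2M}&\text{otherwise}.
\end{cases}
\]
Some of these sets will be made smaller, using three ingredients.

First, for $n\in\Z^d$ with $|n|=1$, let $N_n:=\{2n\pm e_j\mid1\le j\le d\}$.
Let $\Pi\subset\Lambda_1$ be the convex hull of $0$ and a small cube around $(10^{-1},\dots,10^{-d})$.
The cube is so small that for each $\nu\in\bigcup_nN_n$, the form $\ip{\cdot}{\nu}$ is strictly positive or strictly negative on $\Pi\setminus\{0\}$.
In the former case we call $\nu$ positive.

Second, fix a bijection $\iota$ from the subsets of $F$ to $\{1,\dots,2^{\#F}\}$.
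For $t\in\R$, let $J(t)$ be the subset $J$ with $|t-20\iota(J)|<10$, and let $J(t):=\varnothing$ if there is none.

Third, let $\{t\}$ be the fractional part of $t$ and $\|t\|$ its distance to $\Z$.
Put $g(t):=\frac12(1-\{t\}/\delta)_+$.
With coordinate indices taken modulo $d$, define the $\Z^d$-periodic sets
\[
E_{i,j}:=\big\{s\mid\{s_{i+j}\}\le\delta^2+g(s_i)\big\}\quad(j=1,2),\qquad
H_i:=\big\{s\mid\|s_i\|/\delta+2\|s_{i+j}\|\le1\text{ for }j=1,2\big\}.
\]

We intersect the default sets with the following conditions on $s$.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} In $U(0,-o,o)$: $s\in\Pi$. In $U(n,o,-o)$ with $|n|=1$: $\ip s\nu\ge0$ for all positive $\nu\in N_n$.
\item\label{R2} In $U(0,o,a)$, where $a\in A_+$ is the spin or a follower: $s\in[0,1]^d$.
In $U(0,o,c(v,i))$: $s$ lies in one of the \textbf{windows} $20\iota(J)e_i+[0,1]^d$, $J\subset F$.
\item\label{R3} In $U(0,\pm\sigma,b)$, where $b\in A_+$ is a follower: $\|s_j\|\le\delta$ for all $j$.
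\item\label{R4} In $U(0,\sigma,c(v,i))$: $s\in E$ if $\#J(s_i)$ is even, and $s\notin E$ if it is odd.
Here $E=E_{i,1}$ for $v\in\cD$, and $E=E_{i,2}$ for $v\in-\cD$.
\item\label{R5} In $U(-v,f,c(v,i))$, where $f\in F$: $f\notin J(s_i)$.
\item\label{R6} In $U(v,c(v,i),c(-v,i))$, where $v\in\cD$: $s\in H_i$.
\end{enumerate}
No two of these conditions concern the same slot or opposite slots.
They therefore extend uniquely to a family with $U_{-w}=-U_w$.

\begin{assumption}\label{asm}
The set $K$ is contained in $\intr\Lambda_{R+1/2}$, and
\[
\Lambda_{R+1/2-\eta/3}\setminus K=\bigcup_{w\in W}(w+\tau U_w).
\]
\end{assumption}

\begin{remark}
The particles carry no marks: roles will be read off from their relative positions.
Rule~\ref{R1} makes the scaffold of frames rigid, \ref{R2} confines the other particles, and~\ref{R3} ties the followers to the spins.
Rules~\ref{R4} and~\ref{R6} join two spins through a pair of couplers.
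Rule~\ref{R5} switches this coupling off when a frame is damaged.
\end{remark}

\subsection{Crystallization}

\begin{theorem}\label{thm:main}
For every $d\ge3$ and $0<\varepsilon<1/4$, there exist a polyhedron $T\subset\R^d$ and $z_0<\infty$ such that, for all $z\ge z_0$, the hard-core gas of translates of $T$ has a Gibbs measure $\P$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\P$ is $\Z^d$-invariant, and its translates by distinct vectors of $[0,1)^d$ are mutually singular.
\item Almost surely, for each $1\le i\le d$, the Bragg amplitude $\lim_{r\to\infty}|\Lambda_r|^{-1}\sum_{x\in X\cap\Lambda_r}e^{2\pi\ii x_i}$ exists and is a positive real number.
\item Almost surely, for all large $r$, a fraction at least $1-\varepsilon$ of the particles in $\Lambda_r$ lie within distance $\varepsilon$ of $\Z^d$.
\end{enumerate}
\end{theorem}

\begin{remark}
At small $z$ the Gibbs measure is unique, hence translation invariant, so the gas has a fluid--crystal transition.
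A linear change of coordinates replaces $\Z^d$ by any other lattice.
\end{remark}

By Proposition~\ref{prop:realize} below, some polyhedron satisfies Assumption~\ref{asm} up to a null set.
In the rest of this section we use only that assumption.
Until Section~\ref{sec:deduction}, probabilities refer to the Gibbs distribution on a large torus whose side is a multiple of $2L$.
All estimates are uniform in that side.

\subsubsection{Molecules and their volumes}

Let $X$ be admissible.
Two particles are \textbf{in range} if their distance is at most $R+1/2-\eta/3$.
Their difference is then within $2M\tau$ of a unique slot, whose label we attach to it.
In particular, it is within $3\eta$ of an integer vector of norm at most $R$.
Being at distance less than $1/4$ is therefore an equivalence relation, and we call its classes \textbf{molecules}.
Molecules have diameter at most $3\eta$ and mutual distances at least $1-3\eta$.

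\begin{lemma}\label{lem:roles}
Suppose that a molecule contains particles $x_o,x_{-o}$ such that $x_o-x_{-o}$ has label $2\se_o$.
Then every particle $y$ within distance $R+1/4$ of $x_o$ has a unique representation
\[
y=x_o+n+p_a-p_o+\tau u,\qquad n\in\Z^d,\quad |n|\le R,\quad a\in A,\quad |u|\le2M.
\]
No two particles have the same pair $(n,a)$.
\end{lemma}

\begin{proof}
For three particles pairwise in range, the three slots around the triangle have a sum of norm at most $6M\tau$.
For small $\tau$ this sum must vanish, and by the choice of the offsets the three labels then sum to zero.
Let $q-\se_o$ be the label of $y-x_o$, where the zero vector has label $0$.
Then $q+\se_o$ is the label of $y-x_{-o}$, so $\|q\pm\se_o\|_1\in\{0,2\}$.
The larger of these two norms is $\|q\|_1+1$.
Hence $q=\se_a$ for some $a\in A$.
The last assertion holds because $0$ is not a slot.
\end{proof}

We call $n$, $a$ and $u$ the \textbf{cell}, \textbf{role} and \textbf{displacement} of $y$ relative to the molecule.
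Two such particles in range of each other are compatible if and only if $u'-u\in U(n'-n,a,a')$.
A molecule as in the lemma is \textbf{framed} if it contains all frame roles, and \textbf{complete} if it contains all roles.
Its anchor $x_o$ is unique.
The inversion $x\mapsto-x$ preserves admissibility and framed molecules, and it negates roles and cells.

Let $B$ be framed.
Every particle with a frame role relative to $B$ has $|u|\le5$, as one sees by comparing it with $x_o$ or $x_{-o}$.
A cell $n$ of $B$ contains all frame roles if and only if it contains a framed molecule $B'$.
In that case the roles in $B'$ relative to $B$ and to $B'$ agree, since labels add.
Let $\Delta(B,B')$ be the displacement of the anchor of $B'$ relative to $B$.
Let $\pi(B):=(x_o-x_{-o}-2p_o)/\tau\in\Pi$, and let $Q_B$ be the unit cube centered at the anchor of $B$.
Finally, let $V=V(X)$ be the set of points not covered by the cubes $Q_B$ of the \emph{complete} molecules.

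\begin{lemma}\label{lem:volume}
\begin{enumerate}[label=(\alph*)]
\item If $B,B'$ are framed and $B'$ lies in a cell $n$ of $B$ with $|n|=1$, then $\Delta=\Delta(B,B')$ satisfies $|\Delta|\le2\ip\Delta n$.
If $n=e_1$, then also $|\pi(B')|\le C|\Delta|$.
\item The cubes $Q_B$ of the framed molecules have disjoint interiors, and
\begin{equation}\label{eq:volume}
\#(X\cap\Lambda_r)\le m|\Lambda_{r+1}|-\tfrac12|V\cap\Lambda_r|.
\end{equation}
\end{enumerate}
The bound~\eqref{eq:volume} also holds for the total number of particles in the molecules that meet $\Lambda_r$.
\end{lemma}

\begin{proof}
(a) For positive $\nu\in N_n$, rule~\ref{R1} gives $\ip\Delta\nu\ge\ip{\pi(B')}\nu\ge0$.
If $\nu\in N_n$ is not positive, then $-\nu\in N_{-n}$ is positive, and exchanging $B$ and $B'$ again gives $\ip\Delta\nu\ge0$.
Together these inequalities say that $|\Delta|\le2\ip\Delta n$.
For the second claim, take $\nu=e_1\in N_{e_1}$.

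(b) By (a), some $i$ has $n_i\ne0$ and $n_i\Delta_i\ge0$.
Thus anchors are at distance at least $1$.

Next, an incomplete molecule has at most $m-1$ particles.
Indeed, the labels of its particles relative to one of them have pairwise $\ell^1$-distances $2$.
If two of them differ by some $2\se_a$, the proof of Lemma~\ref{lem:roles} puts all of them in a translate of $\{\se_b\mid b\in A\}$, and a molecule that fills this translate is complete.
Otherwise they are equidistant in the Euclidean space $\R^{m/2}$, so there are at most $m/2+1$ of them.

Allocate $Q_B$ to each complete molecule.
To each other molecule, allocate a cube of side $1-6\eta$ centered at one of its particles.
These cubes have disjoint interiors.
The number of particles per allocated volume is $m$ in the first case and at most $m-\frac12$ in the second.
This gives~\eqref{eq:volume} and the last assertion.
\end{proof}

\subsubsection{The conditional spin system}

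The \textbf{skeleton} of $X$ is obtained by deleting all non-frame particles from all framed molecules.
Let $\cA$ be the $\sigma$-algebra generated by the skeleton and by the list of spin and follower roles that are occupied in each framed molecule.
The \textbf{phase} of a particle $x$ is $\theta_x:=x/\tau\bmod\Z^d$.
On $\R/\Z$, put
\[
h(t):=(1-\|t\|/\delta)_+^2,\qquad \check g(t):=g(-t),\qquad \varphi:=g*h*\check g\ge0.
\]

\begin{proposition}\label{prop:spin}
Given $\cA$, the phases of the spins in the framed molecules have a density proportional to
\begin{equation}\label{eq:ferro}
\prod_{e=(x,x')}w_e(\theta_{x'}-\theta_x).
\end{equation}
The product runs over the edges of an $\cA$-measurable multigraph, and each $w_e\ge0$ has non-negative, summable Fourier coefficients.
If a framed molecule lies in a cell $v\in\cD$ of another, and both contain a particle with role $\sigma$, then these two particles are joined by $d$ \textbf{bonds}, that is, edges with weights
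\[
w_e(\theta)=\varphi(\theta_i)+\varphi_0,\qquad 1\le i\le d,
\]
where $\varphi_0$ is a constant with $0\le\varphi_0\le10\delta\hat\varphi(0)$.
Moreover, $\hat\varphi(j)>0$ for all $j\in\Z$, and
\begin{equation}\label{eq:kappa}
\kappa:=\sup_j\big|\log\hat\varphi(j+1)-2\log\hat\varphi(j)+\log\hat\varphi(j-1)\big|\le C\delta^2.
\end{equation}
\end{proposition}

The proof rests on the fact that a frame screens its molecule from all unintended interactions.
In a framed molecule, the \textbf{home} of a non-frame role in $A_+$ is the set of positions allowed by~\ref{R2}.
Homes of negative roles are defined by inversion.
References to~\ref{R3}--\ref{R6} will include their images under inversion.

\begin{lemma}\label{lem:screen}
Let $Y$ be a skeleton.
The admissible configurations with skeleton $Y$ are exactly those obtained by placing at most one particle in each home of each framed molecule of $Y$, subject only to the conditions~\ref{R3}--\ref{R6}.
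\end{lemma}

\begin{proof}
Necessity is clear.
For sufficiency, let $x$ be a particle placed in a home in the framed molecule $B$, so that its displacement is at most $M-5$.
Let $y$ be another particle.
We may assume that $|y-x|<R+1/2$.
The frame particle of $B$ whose offset lies in the orthant of $y-x$ is then within distance $R+1/2-\eta/3$ of $y$.

If $y\in Y$, it follows that $y$ is within $R+6\eta$ of the anchor of $B$, so Lemma~\ref{lem:roles} applies to it.
Its displacement is at most $5$ if it has a frame role, and at most $M$ otherwise.

If $y$ was placed in another framed molecule $B'$, the same argument, applied at both ends, gives frame particles of $B$ and $B'$ that are in range.
Hence $B'$ lies in a cell of $B$, and the displacement of $y$ relative to $B$ is at most $(M-5)+5$.
This bound also holds if $y$ was placed in $B$.

In every case $y-x$ is near a slot, and the relative displacement lies in the default set of that slot.
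So only~\ref{R3}--\ref{R6} remain to be imposed.
The added particles join molecules that are already framed, so the skeleton is unchanged.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spin}]
By~\eqref{eq:split} and Lemma~\ref{lem:screen}, given the skeleton, each home is either empty, with weight $1$, or occupied, with weight $z\,dx$, subject to~\ref{R3}--\ref{R6}.
The home of a spin or follower, and each window of a coupler, is a cube of side $\tau$.
Integration over it is therefore $\tau^d$ times Haar integration over the phase.
Since all slots lie in $\tau\Z^d$, relative displacements agree with differences of phases modulo $\Z^d$.
We fix the spins and integrate out the other particles.

A follower contributes a constant unless both spins of its molecule are present.
If they are, it contributes an edge between them whose weight is proportional to $\one_{\Lambda_\delta}*\one_{\Lambda_\delta}$.
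This weight has non-negative, summable Fourier coefficients.

Consider the coupler $c(v,i)$ of a framed molecule.
We call $v$ its \textbf{partner cell}, and the role $c(-v,i)$ in that cell its partner.
The coupler is constrained only by the spin $\sigma$ of its own molecule, by its partner, and by the frame particles of the partner cell.
Let $F'\subset F$ be the set of frame roles missing from the partner cell.
By~\ref{R5}, the available windows are exactly those with $J\subset F'$.
Here we use that a displacement of at most $6$ from $20\iota(J)$ does not change $J(\cdot)$.

Suppose that $F'\ne\varnothing$.
The partner, if present, belongs to the skeleton, and~\ref{R6} restricts the phase of the coupler to the same set in every window.
By~\ref{R4}, the spin allows complementary sets of phases in the windows with $\#J$ even and with $\#J$ odd.
A non-empty set has equally many even and odd subsets.
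The total volume available to the coupler is therefore independent of the spin, and the coupler contributes a constant.

Suppose that $F'=\varnothing$, say with $v\in\cD$.
Both molecules are then framed, and both couplers are confined to the window $J=\varnothing$.
If one of the two spins is absent, the pair of couplers contributes a constant, by invariance of Haar measure.
If the spins are present, with phases $\theta,\theta'$, the pair contributes
\[
1+2z\tau^d(\delta^2+\delta/4)+z^2\tau^{2d}\,(\one_{E_{i,1}}*\one_{H_i}*\one_{-E_{i,2}})(\theta'-\theta).
\]
The set $E_{i,1}$ depends only on the coordinates $i,i+1$, and $E_{i,2}$ only on $i,i+2$.
So the Fourier coefficients of the triple convolution vanish except at the frequencies $je_i$, where they equal $|\hat g(j)+\delta^2\one_{j=0}|^2\,\hat h(j)$.
As $\hat g(0)=\delta/4$, the contribution is proportional to $\varphi(\theta'_i-\theta_i)+\varphi_0$, where $\varphi_0\downarrow((1+4\delta)^2-1)\hat\varphi(0)$ as $z\to\infty$.
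By inversion, couplers with negative roles give edges of the same form between spins with role $-\sigma$.

Finally, direct integration gives $\hat\varphi(j)=|\hat g(j)|^2\hat h(j)=\delta^3\psi(2\pi\delta j)$, where
\[
\psi(u)=\frac{(1-\cos u)^2+(u-\sin u)^2}{u^4}\cdot\frac{u-\sin u}{u^3},\qquad\psi(0)=\frac1{24}.
\]
This function is smooth and positive on $\R$.
As $|u|\to\infty$, the function $u^4\psi(u)$ tends to $1$ and its first two derivatives stay bounded.
Thus $\hat\varphi$ is summable and $(\log\psi)''$ is bounded, which proves~\eqref{eq:kappa}.
\end{proof}

\subsubsection{Connectivity at high fugacity}

A framed molecule is \textbf{full} if it contains both spins and all followers.
Two full molecules are adjacent if one lies in a cell $v\in\cD$ of the other.
Call $y\in\Z^d$ \textbf{good} if there is a connected set $\cC_y$ of full molecules, with anchors in $Ly+\Lambda_{2L}$, whose cubes cover a fraction at least $1-\alpha$ of $Ly+\Lambda_L$.
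This event belongs to $\cA$ and depends only on the particles in $Ly+\Lambda_{2L+1}$.

\begin{proposition}\label{prop:good}
Given the particles outside $\Lambda_{4L}$, the conditional probability that $0$ is good tends to $1$ as $z\to\infty$, uniformly in those particles.
\end{proposition}

We show that the number of particles typically cannot be increased by a local modification.
This bounds $|V|$ by a surface term whose constant does not depend on $\ell$.
Severing the bonds of length $\ell$ would require much more uncovered volume than that.

Call a finite set $S\subset\R^d$ \textbf{insertable} into an admissible configuration $X'$ if the following two conditions hold.
\begin{enumerate}[label=(I\arabic*)]
\item\label{I1} Every molecule of $X'$ within distance $R+3/4$ of $S$ is complete.
\item\label{I2} Let $y\in S$, and let $y'\ne y$ be a point of $S$ or the anchor of a molecule $B'$ as in~\ref{I1}, with $|y'-y|\le R+7/8$.
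Then $y'-y=n+\tau\Delta$ with $n\in\Z^d\setminus\{0\}$ and $|\Delta|\le1$.
If $|n|=1$, then $\ip\Delta\nu\ge L^{-2}+3d|\pi(B')|$ for all $\nu\in N_n$, the last term being omitted when $y'\in S$.
\end{enumerate}
Call $X$ \textbf{improvable} if, after deleting some molecules contained in $\Lambda_{4L}$, there is an insertable set $S\subset\Lambda_{4L-R-3}$ such that $m\,\#S$ exceeds the number of deleted particles.

\begin{lemma}\label{lem:improve}
Given the particles outside $\Lambda_{4L}$, the conditional probability that $X$ is improvable is $O(1/z)$, uniformly in those particles.
\end{lemma}

\begin{proof}
Let $X$ be improvable.
Delete the molecules in question, and also the couplers whose partner cell contains a point of $S$.
We claim that the ways of restoring these couplers and adding a complete molecule near each point of $S$ have Lebesgue measure at least some $c>0$ that does not depend on $X$ or $z$.

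First place the new frames.
Put the particle of role $f$ within $\tau L^{-2}/(100d)$ of $y+p_f-p_o$, for $y\in S$, with $\pi(B)\in\Pi$ for each new molecule $B$.
By~\ref{I1} and~\ref{I2}, the default bounds between frame particles and rule~\ref{R1} hold.
Together with the old skeleton we thus obtain a skeleton, to which Lemma~\ref{lem:screen} applies.
Place the spins and followers of each new molecule with phases within $\delta/2$ of $0$.
Place all missing couplers in their windows $J=\varnothing$.
The partner cell of each is either empty or framed.
In the first case the coupler has volume at least $\tau^d\delta^2$ available.
In the second case the pair of couplers has volume at least $\tau^{2d}\delta^4\hat h(0)$ available, whatever the spins, by the computation in the proof of Proposition~\ref{prop:spin}.
The number of particles in $\Lambda_{4L}$ is bounded by some $N$ independent of $X$ and $z$, so the claim follows.

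For $X'\subset\Lambda_{4L}$, let $v_q(X')$ be the measure of the set of $q$-tuples in $\Lambda_{4L}$ that form an admissible configuration together with $X'$ and the outside particles.
We have shown that the part in $\Lambda_{4L}$ of an improvable configuration splits as $X'\sqcup X''$, with $v_q(X')\ge c$ for some $q>\#X''$.
By~\eqref{eq:split}, for $z\ge1$, the total weight of improvable configurations is at most
\[
\frac{e^{|\Lambda_{4L}|}}{cz}\sum_{q\le N}\int z^{\#X'+q}\,v_q(X')\,\lambda(dX').
\]
By~\eqref{eq:split} again, the sum is at most $N!\,2^N$ times the partition function.
\end{proof}

\begin{lemma}\label{lem:surface}
If $X$ is not improvable, then $|V\cap\Lambda_{2L}|\le C_mL^{d-1}$.
\end{lemma}

\begin{proof}
In this proof, $C_*$ denotes constants that may depend on $\alpha$, $\ell$ and $\tau$, but not on $L$ or $\delta$.
Put $t:=\lceil20dR/\tau\rceil$ and $k:=Rt$.

\emph{Step 1: a crude bound.}
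Delete the molecules that meet $\Lambda_{4L-1}$.
Since $\ip n\nu\ge1$ for $\nu\in N_n$, the set $(1+L^{-2})\Z^d\cap\Lambda_{4L-R-3}$ is then insertable.
Comparison with~\eqref{eq:volume} gives $|V\cap\Lambda_{4L}|\le C_*L^{d-1}$.
By averaging, some multiple $r\in[2L,3L]$ of $k$ satisfies
\begin{equation}\label{eq:shell}
|V\cap(\Lambda_{r+3k}\setminus\Lambda_{r-3k})|\le C_*L^{d-2}.
\end{equation}

\emph{Step 2: rigidity.}
Suppose that $|V\cap(x+\Lambda_{3k})|\le\vartheta$, where $\vartheta>0$ is small.
We claim that, in $x+\Lambda_{2k}$, all molecules are complete, satisfy $|\pi(B)|\le C_*\vartheta$, and have anchors within $C_*\vartheta$ of a single translate of $\Z^d$.

Some complete molecule lies within distance $1$ of $x$.
Let $B$ be a complete molecule with anchor $x_o\in x+\Lambda_{3k-3}$.
The cube $x_o\pm e_i+\Lambda_{1/8}$ is not contained in $V$, so the cell $\pm e_i$ of $B$ contains a complete molecule $B'$.
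Between the facing sides of $Q_B$ and $Q_{B'}$ there is a gap of thickness $\tau|\Delta_i(B,B')|$.
Its central part, of cross-section $2^{1-d}$, lies in $V$.
Lemma~\ref{lem:volume}(a) now gives $|\Delta(B,B')|\le C_*\vartheta$, and likewise $|\pi(B)|\le C_*\vartheta$.
Proceeding from cell to cell, we fill every cell in $x+\Lambda_{2k+2}$ with a complete molecule.
By Lemma~\ref{lem:roles} there is no room for any other particle, which proves the claim.

\emph{Step 3: bridges.}
Tile the faces of $\Lambda_r$ by $(d-1)$-dimensional cubes of side $k$, called patches.
A patch is regular if it is at distance at least $2k$ from the other faces and its center $x$ satisfies the hypothesis of Step~2.
The constant $\vartheta$ will depend only on $\alpha,\ell,\tau$.
So, by~\eqref{eq:shell}, at most $C_*L^{d-2}$ patches are not regular.

Delete all molecules meeting $\Lambda_r$.
Let $S$ contain the core $\{(1+L^{-2})n\mid n\in\Z^d,\ |n|\le r-t\}$, together with one bridge for each regular patch.
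We describe the bridge for a patch on the face $x_1=r$.
The other faces are treated alike, since~\ref{I1} and~\ref{I2} are invariant under the symmetries of the cube.

Write the translate from Step~2 as $\beta+\Z^d$, with $\beta_1\in[2d,2d+1)$ and $\beta_j\in[0,1)$ for $j\ge2$.
Let $n^*$ be the integer with $n^*+\beta_1\in[r+1,r+2)$, so that $r-2d<n^*<r$.
Let $\chi$ equal $0$ on $(-\infty,r-t]$, equal $1$ on $[n^*,\infty)$, and be linear in between.
Its slope there lies in $[1/t,2/t]$.
Put
\[
\Phi(n):=(1+L^{-2})n+\chi(n_1)\beta.
\]
The bridge consists of the points $\Phi(n)$ with $r-t<n_1<n^*$ and with $(n_2,\dots,n_d)$ in the patch, at distance at least $R+3$ from its relative boundary.
We also delete those molecules from Step~2 with anchors near $n+\beta$, where $n_1<n^*$ and $(n_2,\dots,n_d)$ is in the patch.
All deleted molecules meet $\Lambda_{r+2}$.

We check that $S$ is insertable.
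Distinct bridges are more than $R+1$ apart, and so are the core and the remaining particles.
A remaining molecule within $R+3/4$ of the bridge is complete, by Step~2.
Its anchor is within $C_*\vartheta+4/L$ of some $\Phi(n)$ with $n_1\ge n^*$.
The core points are also of the form $\Phi(n)$.
The choice of $t$ thus gives $|\Delta|\le1$ in~\ref{I2}.

For a pair whose indices differ by $n$, with $|n|=1$, we have $\tau\Delta=L^{-2}n+s\,n_1\beta$ with $s\ge0$, up to the error just mentioned if the pair includes an old anchor.
For $\nu\in N_n$ we have $\ip n\nu\ge1$, and if $n_1\ne0$ then
\[
\ip{n_1\beta}\nu\ge2\big(\beta_1-(d-1)\big)-\beta_1\ge2.
\]
This settles pairs of new points.
If the pair includes an old anchor, then $n_1\ne0$ and $s\ge1/t$.
The margin $2/t$ absorbs the error and the term $3d|\pi(B')|$ once $\vartheta$ is small and $L$ is large.

\emph{Step 4: counting.}
Each bridge has at least $(t-2d)(k-2R-7)^{d-1}\ge(t-C)k^{d-1}$ points, because $k=Rt$.
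The volume of $\Lambda_r\setminus\Lambda_{r-t}$ is at most $tk^{d-1}$ times the number of patches.
Hence
\[
\#S\ge|\Lambda_r|-CL^{d-1}-C_*L^{d-2}.
\]
By Lemma~\ref{lem:volume}, at most $m|\Lambda_{r+3}|-\frac12|V\cap\Lambda_r|$ particles were deleted.
Since $X$ is not improvable, the lemma follows for large $L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:good}]
By Lemmas~\ref{lem:improve} and~\ref{lem:surface}, it suffices to show that $0$ is good whenever $|V\cap\Lambda_{2L}|\le C_mL^{d-1}$.
We consider the components of the graph of complete molecules with anchors in $\Lambda_{2L}$.

Let $V^+\supset V$ be the set of points at distance more than $1/2-10\tau$ from all anchors of complete molecules.
If $v\in\pm\cD$ and $x,x+v\notin V^+$, then the molecules covering $x$ and $x+v$ are adjacent.
Indeed, their anchors are at distance at most $R$, so their difference is within $5\tau$ of an integer vector, which must be $v$.

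Tile $\Lambda_L$ by cubes $G$ of side $\ell^2$, and let $G^+$ be the concentric cube of side $7\ell^2$.
Call $G$ sound if $|V\cap G^+|\le\ell^{2d-3/2}$.
For small $\tau$ this implies $|V^+\cap G^+|\le2\ell^{2d-3/2}$.
At most $C_m\ell^{-1/2}(L/\ell^2)^{d-1}$ cubes are not sound.

Let $G,G'$ be sound cubes that are equal or share a face, and let $x\in G$ and $x'\in G'$ be independent and uniform.
For each $n\in\Z^d$ with $|n|\le2\ell^2+1$, fix a coordinatewise monotone path from $0$ to $n$ with at most $4d\ell$ steps in $\pm\cD$.
Its translate by $x$ meets $V^+$ with probability at most $C\ell^{-1/2}$.
Given $x$, the event $|x'-x-n|\le1$ has probability at most $2^d\ell^{-2d}$.
Sum over $n$.
With probability at least $1-C\ell^{-1/2}$, we have $x'\notin V$ and all translated paths ending within distance $1$ of $x'$ avoid $V^+$.
One of these paths ends in the unit cube that covers $x'$.
Thus $x$ and $x'$ are covered by the same component with probability at least $1-C\ell^{-1/2}$.

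It follows that a single component covers a fraction $1-C\ell^{-1/2}$ of each sound cube, and that this component is the same for sound cubes sharing a face.
Now join two independent uniform cubes by changing one coordinate after another.
This chain passes through a given cube with probability at most $d(2L/\ell^2)^{1-d}$.
It therefore consists of sound cubes with probability at least $1-C_m\ell^{-1/2}$.
Hence one component covers a fraction $1-C_m\ell^{-1/2}$ of $\Lambda_L$.
This is at least $1-\alpha$ for large $\ell$, since $m$ does not depend on $\ell$.
\end{proof}

\subsubsection{Long-range order}

For $y\in\Z^d$ and $1\le i\le d$, define
\[
S^i_y:=|\Lambda_L|^{-1}\sum_{x\in X\cap(Ly+\Lambda_L)}e^{2\pi\ii x_i/\tau}.
\]
By~\eqref{eq:volume}, $|S_y^i|\le(1+\alpha)m$.

\begin{proposition}\label{prop:LRO}
For all $y,y'\in2\Z^d$, on all sufficiently large tori,
\[
\operatorname{Re}\E\big[S^i_y\,\overline{S^i_{y'}}\big]\ge(1-C\alpha)m^2.
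\]
\end{proposition}

The main ingredient is a lower bound on correlations in terms of random paths.

\begin{lemma}\label{lem:current}
Consider a probability density of the form~\eqref{eq:ferro} on a finite multigraph, where each $w_e\ge0$ has non-negative, summable Fourier coefficients.
Let $\rho$ be a probability measure on self-avoiding paths from $x$ to $x'$ that use only edges with $w_e(\theta)=\varphi(\theta_i)$.
Then
\[
\E\cos2\pi(\theta_x-\theta_{x'})_i\ge\Xi^{-5/3},\qquad\text{where }\ \Xi:=\iint e^{3\kappa\,\#(\gamma\cap\gamma')}\,\rho(d\gamma)\,\rho(d\gamma')
\]
and $\#(\gamma\cap\gamma')$ is the number of common edges.
\end{lemma}

\begin{proof}
For a $\Z^d$-valued current $j=(j_e)$, put $\mathsf W(j):=\prod_e\hat w_e(j_e)$.
The numbers $\hat w_e$ are real Fourier coefficients of real functions, so $\mathsf W(-j)=\mathsf W(j)$.
Let $Z(q)$ be the sum of $\mathsf W(j)$ over the currents with divergence $q$.
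It is a Fourier coefficient of the non-negative function~\eqref{eq:ferro}, so $0\le Z(q)\le Z(0)$.
Let $\langle\cdot\rangle$ be the average over divergence-free currents with weights $\mathsf W(j)/Z(0)$.

Identify a path $\gamma$ with the current that carries $e_i$ along it.
Since $\hat\varphi>0$, adding $\pm\gamma$ preserves the set $\{\mathsf W>0\}$.
On this set define
\[
\Psi_\pm(j):=\int\frac{\mathsf W(j\pm\gamma)}{\mathsf W(j)}\,\rho(d\gamma).
\]
Then $\langle\Psi_+\rangle=\E\cos2\pi(\theta_x-\theta_{x'})_i$.
For paths $\gamma_1,\dots,\gamma_n$ with arbitrary orientations, \eqref{eq:kappa} gives, edge by edge,
\[
\bigg|\sum_a\log\frac{\mathsf W(j+\gamma_a)}{\mathsf W(j)}-\log\frac{\mathsf W(j+\sum_a\gamma_a)}{\mathsf W(j)}\bigg|\le\kappa\sum_{a<b}\#(\gamma_a\cap\gamma_b).
\]
The current $\gamma-\gamma'$ is divergence-free.
Hence, by Jensen's inequality,
\[
\langle\Psi_+\Psi_-\rangle\ge\iint e^{-\kappa\,\#(\gamma\cap\gamma')}\,\rho(d\gamma)\,\rho(d\gamma')\ge\Xi^{-1/3}.
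\]
Similarly, $Z(q)\le Z(0)$ and H\"older's inequality give $\langle\Psi_+^3\rangle\le\Xi$.
The symmetry $j\mapsto-j$ gives $\langle\Psi_+^2\rangle=\langle\Psi_-^2\rangle\ge\langle\Psi_+\Psi_-\rangle$.
By the Cauchy--Schwarz inequality,
$\langle\Psi_+\rangle\ge\langle\Psi_+^2\rangle^2/\langle\Psi_+^3\rangle\ge\Xi^{-5/3}$.
\end{proof}

A \textbf{route} of length $2n$ is a sequence $\Gamma_0=0,\Gamma_1,\dots,\Gamma_{2n}=2ne_1$ in $\Z^d$ such that $\Gamma_k$ has first coordinate $k$ and $|\Gamma_{k+1}-\Gamma_k|=1$.
For two routes, put $I(\Gamma,\Gamma'):=\#\{k\mid|\Gamma_k-\Gamma'_k|\le8\}$.
The next lemma is a variant of the second-moment argument of~\cite{BPP}.

\begin{lemma}\label{lem:routes}
There exist $p<1$ and $a>0$, depending only on $\alpha$, with the following property.
For every $n\ge1$, in independent site percolation with parameter $p$, there is with probability at least $1-\alpha$ a probability measure $\rho$ on open routes of length $2n$ such that $\iint e^{aI}\,d\rho\,d\rho\le1+\alpha$.
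\end{lemma}

\begin{proof}
By~\cite[Theorem~1.1(a)]{BPP}, there is a process $(Y_k)$ on $\Z$, with $Y_0=0$ and steps $\pm1$, such that
$\P(Y_{k+j}=x\mid Y_0,\dots,Y_k)\le Cj^{-3/4}$ for all $k\ge0$, $j\ge1$ and $x$.
Take an independent copy $(Y'_k)$, set $\Gamma_k=(k,Y_k,Y'_k,0,\dots,0)$ for $k\le n$, and continue by reflection in the hyperplane $x_1=n$.
Let $\rho_0$ be the law of this route.

Fix a route $\Gamma'$ of this form and times $0=k_0<k_1<\dots<k_j\le n$.
The probability that $|\Gamma_k-\Gamma_k'|\le8$ at all these times is at most $\prod_{s=1}^jC(k_s-k_{s-1})^{-3/2}$.
Expanding in $b:=e^{2a}-1$, we obtain
\begin{equation}\label{eq:EIT}
\iint e^{aI}\,d\rho_0\,d\rho_0\le(1+b)\sum_{j\ge0}(Cb)^j,
\end{equation}
which tends to $1$ as $a\to0$, uniformly in $n$.

Put $\tilde\rho:=p^{-(2n+1)}\one_{\{\Gamma\text{ open}\}}\rho_0$.
Its total mass has mean $1$ and second moment at most $\iint p^{-I}d\rho_0\,d\rho_0$.
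Also,
\[
\E\iint(e^{aI}-1)\,d\tilde\rho\,d\tilde\rho\le\iint p^{-I}(e^{aI}-1)\,d\rho_0\,d\rho_0.
\]
By~\eqref{eq:EIT}, the variance of the mass and the last integral tend to $0$ as $p\to1$ and $a\to0$, uniformly in $n$.
By the inequalities of Chebyshev and Markov, we may take $\rho$ to be the normalization of $\tilde\rho$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:LRO}]
Condition on $\cA$ and expand the weights $\varphi+\varphi_0$ of the bonds, as in the Edwards--Sokal coupling~\cite{ES}.
Each bond is then either open, with weight $\varphi$, or closed, with weight $\varphi_0$.
Given the states of the other bonds, a bond $e$ is open with probability $\E'\varphi/(\E'\varphi+\varphi_0)$.
Here $\E'\varphi$ is the mean of its open weight in the spin system without $e$.
All Fourier coefficients of that system are non-negative, so $\E'\varphi\ge\hat\varphi(0)$.
Thus, given $\cA$, the open bonds dominate independent percolation with parameter $1-10\delta$.

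Call $y\in\Z^d$ open if it is good and all bonds between molecules with anchors in $Ly+\Lambda_{2L}$ are open.
We use the theorem of Liggett--Schonmann--Stacey~\cite{LSS} in the following form.
Suppose that each variable of a $\{0,1\}$-valued field on a discrete torus equals $1$ with conditional probability at least $p'$, given all variables at distance $7$ or more.
Then the field dominates an independent field whose density tends to $1$ as $p'\to1$, uniformly in the torus.

By Proposition~\ref{prop:good}, this applies to the good sites.
Given $\cA$, it also applies to the condition on the bonds, evaluated in the dominated independent percolation, where that condition fails with probability at most $CL^d\delta$.
So, for small $\delta$ and large $z$, the open sites dominate independent percolation with the parameter $p$ of Lemma~\ref{lem:routes}.

Suppose first that $y=0$ and $y'=2ne_1$.
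The event in Lemma~\ref{lem:routes} is increasing, so it has probability at least $1-\alpha$.
Condition on $\cA$ and the states of the bonds, and suppose that this event occurs.
Fix a set $\cC_u$ for each good site $u$.
If $u,u'$ are good and $|u-u'|=1$, their boxes overlap in a fraction at least $2^{-d}>2\alpha$ of their volume.
The cubes $Q_B$ have disjoint interiors, so $\cC_u$ and $\cC_{u'}$ share a molecule.

Let $B\in\cC_y$ and $B'\in\cC_{y'}$, and let $\theta_B,\theta_{B'}$ be the phases of their spins with role $\sigma$.
For each open route $\Gamma$, choose a self-avoiding path of bonds with index $i$ from $B$ to $B'$, each step of which lies within one of the sets $\cC_{\Gamma_k}$.
All bonds of this path are open.
If the paths for $\Gamma$ and $\Gamma'$ share a bond, then $|\Gamma_k-\Gamma'_{k'}|\le4$ for the corresponding indices, whence $|\Gamma_k-\Gamma'_k|\le8$.
The two paths therefore share at most $CL^dI(\Gamma,\Gamma')$ bonds.
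By~\eqref{eq:kappa}, $3\kappa CL^d\le a$ for small $\delta$.
Lemma~\ref{lem:current} then shows that the conditional mean of $\cos2\pi(\theta_B-\theta_{B'})_i$ is at least $1-2\alpha$.

At least $(1-2\alpha)|\Lambda_L|$ molecules of $\cC_y$ lie inside $Ly+\Lambda_L$.
Each has at least $(1-\alpha)m$ followers, whose phases are within $\delta$ of $\theta_B$.
The box contains at most $(1+\alpha)m|\Lambda_L|$ particles in all.
So $S_y^i$ differs by at most $C\alpha m$ from $m$ times the average of $e^{2\pi\ii(\theta_B)_i}$ over these molecules.
The same holds for $y'$, and the proposition follows in this case.

The same argument applies whenever $y'-y$ is a non-zero vector parallel to an axis.
For such pairs it gives $\E|S_y^i|^2\ge(1-C\alpha)m^2$ and $\E|S_y^i-S^i_{y'}|^2\le C\alpha m^2$.
The triangle inequality in $L^2$ extends the last bound to all pairs in $2\Z^d$, and polarization finishes the proof.
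\end{proof}

\subsubsection{Deduction of Theorem~\ref{thm:main}}\label{sec:deduction}

In each bounded region, the torus measures have uniformly bounded densities with respect to a Poisson process.
A subsequence therefore converges on bounded measurable local functions.
As the interaction has finite range, the limit $\mu$ is a translation-invariant Gibbs measure, and it satisfies the bound of Proposition~\ref{prop:LRO}.

By the ergodic theorem for the translations in $2L\Z^d$, the limits
\[
\xi_i(X):=\lim_{r\to\infty}|\Lambda_r|^{-1}\sum_{x\in X\cap\Lambda_r}e^{2\pi\ii x_i/\tau}
\]
exist $\mu$-almost surely.
They are tail measurable, and $\xi_i(X+t)=e^{2\pi\ii t_i/\tau}\xi_i(X)$ for all $t\in\R^d$.
By~\eqref{eq:volume}, $|\xi_i|\le m$, while $\E_\mu|\xi_i|^2\ge(1-C\alpha)m^2$ by Proposition~\ref{prop:LRO}.
Hence the translation-invariant tail event
\[
\Omega_0:=\{|\xi_i|\ge(1-\sqrt\alpha)m\text{ for all }i\}
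\]
has probability at least $1-C\sqrt\alpha>0$.
On $\Omega_0$, define $t(X)\in[0,\tau)^d$ by $\xi_i=|\xi_i|e^{2\pi\ii t_i/\tau}$.
Let $\P$ be the law of $X-t(X)$ under $\mu(\cdot\mid\Omega_0)$.

The Gibbs property is preserved by conditioning on tail-measurable variables, by translations, and by mixtures.
So $\P$ is a Gibbs measure.
It is $\tau\Z^d$-invariant because $t(X)$ is.
Under $\P$, each $\xi_i$ is real and at least $(1-\sqrt\alpha)m$.
Under the translate of $\P$ by $t$, the argument of $\xi_i$ is $2\pi t_i/\tau$.
The translates by distinct $t\in[0,\tau)^d$ are therefore mutually singular.

Finally, the upper density of $X$ is at most $m$.
So, $\P$-almost surely, the average of $1-\cos(2\pi x_i/\tau)$ over $X\cap\Lambda_r$ has upper limit at most $\sqrt\alpha$.
The upper limit of the fraction of particles farther than $\varepsilon\tau$ from $\tau\Z^d$ is thus at most $d\sqrt\alpha/(1-\cos2\pi\varepsilon)$, which is less than $\varepsilon$ for small $\alpha$.
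Taking the polyhedron of Proposition~\ref{prop:realize} and dilating space by $1/\tau$ proves the theorem.\qed

\section{Application to hard polyhedra}\label{sec:app}

It remains to show that Assumption~\ref{asm} can be met by an actual body.
In view of the order~\eqref{eq:order}, the smallness required of $\tau$ must not depend on $\delta$.

\begin{proposition}\label{prop:realize}
For every sufficiently small $\tau$ and all $0<\delta<1/4$, there is a polyhedron whose exclusion set satisfies Assumption~\ref{asm} up to a null set.
\end{proposition}

Apart from the bound $U_w\subset\Lambda_{2M}$ and their symmetry, we need only one property of the sets $U_w$.
Call the vectors $\pm e_j$ directions.

\begin{lemma}\label{lem:rays}
There is $N_0$, independent of $\delta$, such that each set $\Lambda_{2M}\setminus U_w$ is, up to a null set, a union of at most $N_0$ convex polytopes $P$, each of which has a direction $e$ with $|(P+[0,\infty)e)\cap U_w|=0$.
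\end{lemma}

\begin{proof}
By~\ref{R1}--\ref{R6}, the set $U_w$ is an intersection of half-spaces and of polyhedral sets that each depend on at most two coordinates.
The number of their faces in $\Lambda_{2M}$ is bounded independently of $\delta$.
For the complement of a half-space, take a direction pointing away from it.
For the complement of one of the other sets, subdivide it into convex prisms and take the direction of an unused coordinate.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:realize}]
Put $\zeta:=\eta/3$, $\varrho:=R+1/2-\zeta$, and $W_2:=(W\cup\{0\})-(W\cup\{0\})$.
We choose finitely many convex \textbf{pieces} whose differences cover the required set, and join them by thin wires.
The construction uses two scales $r_2\ll r_1$, both much smaller than $\zeta$ and than the distances between distinct points of $W_2$.
We take $W\subset r_2\Z^d$, which is possible since $W$ is rational.
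Steps~1--3 involve neither $\tau$ nor $\delta$.
Constants $C'$ do not depend on $r_1$ or $r_2$.

\emph{Step 1: covering most of the cube.}
Choose one point within $\zeta/8$ of each vertex of $\Lambda_{\varrho/2}$, so that no difference of two distinct chosen points lies in $W_2$.
These points $b$ are fixed before $r_1$.
The cubes $b+\Lambda_{r_1}$ are pieces.
Next, choose at most $C'r_1^{-d}$ points that are $r_1$-dense in $\Lambda_{\varrho/2+\zeta/8}$, again with no difference of distinct points in $W_2$.
Discard those within $2r_1$ of some set $b+W_2$.
The remaining points are also pieces.

Every $v\in\Lambda_\varrho$ equals $b-y$ for some $b$ and some $y\in\Lambda_{\varrho/2+\zeta/8}$.
So the differences of these pieces cover $\Lambda_\varrho$, apart from a set $O$ contained in the $3r_1$-neighborhood of the finite set $\{b-b'\}+W_2$.

\emph{Step 2: covering the rest.}
List the following compact convex sets as $D_1,\dots,D_N$:
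\begin{enumerate}[label=(\roman*),nosep]
\item the cubes of the grid $r_2\Z^d$ that meet $O$ and contain no slot;
\item for each slot $w$ and direction $e$, the half-cube $w+\{y\in\Lambda_{r_2}\mid\ip ye\ge0\}$;
\item for each slot $w$ and direction $e$, $N_0$ copies of the segment $w+[0,r_2]e$.
\end{enumerate}
Then $Nr_2^d\le C'r_1^d$.
Add the pieces $P_j^\pm:=a_j\pm\frac12D_j$, for which $P_j^+-P_j^-=D_j$ by convexity.
Choose the points $a_j\in\Lambda_{\zeta/8}$ one at a time, so that $P_j^\pm$ avoid all translates by $W_2$ of all earlier pieces.
The excluded values of $a_j$ have volume at most $C'(r_1^d+r_1^{-d}r_2^d)$.
This is less than $|\Lambda_{\zeta/8}|$ if first $r_1$ and then $r_2$ is small.

All pieces now lie in $\Lambda_{\varrho/2+\zeta/4}$.
Among their translates by $W\cup\{0\}$, two distinct ones can meet only if they come from $P_j^+$ and $P_j^-$ for the same $j$.
Each translate meets at most one other.

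\emph{Step 3: wires.}
Give each piece a \textbf{port}.
For a piece from Step~1, this is its center.
For $P_j^\pm$ it is $a_j\pm q_j/2$, where $q_j$ is the center of $D_j$ in case (i), and $q_j=w+r_2e$ in cases (ii) and (iii).
Let $O'$ be the union of the translates of all pieces by $W$.
The set $(q_j+D_j)/2$ contains no slot, so no port lies in $O'$.

Each component of $O'$ is a convex set or a union of two intersecting convex sets.
It is therefore compact and star-shaped, and its diameter is at most $2r_1$.
Small Euclidean neighborhoods of the components have disjoint closures that contain no port.
Each neighborhood is star-shaped with respect to a ball, so its boundary is homeomorphic to a sphere.
A segment between two ports can thus be rerouted along these boundaries to avoid $O'$.
Hence we can connect all ports by a finite union $\Gamma$ of polygonal paths in $\Lambda_{\varrho/2+\zeta/3}\setminus O'$.

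Subdivide the paths and move their interior vertices into general position.
Since $d\ge3$ and no two ports differ by a slot, this gives $\Gamma\cap(\Gamma+W)=\varnothing$.
Choose $r_3>0$ so small that $\Gamma^+:=\Gamma+\Lambda_{r_3}$ lies in $\intr\Lambda_{(\varrho+\zeta)/2}$ and is disjoint from $O'$ and from $\Gamma^++W$.
Consider now the difference of any two sets, equal or not, among $\Gamma^+$ and the pieces.
It is at positive distance from $W$, unless it is one of the sets $\pm(P_j^+-P_j^-)$ of type (ii) or (iii).

\emph{Step 4: opening the slots.}
Given $\tau$ and $\delta$, replace each set $D_j$ of type (ii) by
\[
w+\{y\in\Lambda_{r_2}\mid\ip ye\ge2M\tau\}.
\]
Replace the sets of type (iii) by the sets $w+\tau P+[0,r_2]e$, with $(P,e)$ as in Lemma~\ref{lem:rays}, and drop the unused copies.
Redefine $P_j^\pm:=a_j\pm\frac12D_j$ accordingly, and let $T$ be the union of $\Gamma^+$ and all pieces.

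Each piece has moved by at most $2M\tau$ in Hausdorff distance.
So for small $\tau$, independently of $\delta$, each piece still meets $\intr\Gamma^+$.
The one-point pieces lie in $\Gamma^+$, and all other pieces are now full-dimensional.
Thus $T$ is a polyhedron, and $T-T\subset\intr\Lambda_{R+1/2}$.
The set $T-T$ differs from $\intr T-\intr T$ by a null set.

The sets $\pm D_j$ of types (ii) and (iii) meet $\bigcup_w(w+\tau U_w)$ in a null set.
All other differences miss that union for small $\tau$, by Step~3.
On the other hand, the sets of types (ii) and (iii) cover $(w+\Lambda_{r_2})\setminus(w+\tau U_w)$ up to a null set, for every slot $w$.
The rest of $\Lambda_\varrho$ is covered by the differences from Step~1 and the sets of type (i).
This is Assumption~\ref{asm}.
\end{proof}

\end{document}
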